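\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\ord{\operatorname{ord}}
\newcommand\dv{\operatorname{div}}
\newcommand\jac{\operatorname{jac}}
\newcommand\OO{\mathcal{O}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{On the plurigenera of varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the plurigenera of a complex projective $n$-fold $X$ of general type satisfy
$P_m(X)=\big((m-\frac12)^n+o(m^{n-1})\big)\Vol(X)/n!$,
with an error bound that depends only on $n$. We also prove that on a minimal model the fixed part of $|mK_X|$ has degree $o(1)\cdot\Vol(X)$, again uniformly in $X$.
\end{abstract}
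\maketitle

\section{Introduction and known results}

The plurigenera of a minimal surface of general type are given, for $m\ge2$, by
$$P_m=\tfrac12(m-\tfrac12)^2K_X^2+\big(\chi(\OO_X)-\tfrac18K_X^2\big),$$
and the classical inequalities bound the last term by a multiple of $K_X^2$. So the volume determines the first two terms of the Hilbert function, uniformly over all surfaces.

From dimension $3$ on, minimal models are singular and their Cartier indices are unbounded. For a fixed $n$-fold one still has
$P_m=(m-\frac12)^n\Vol(X)/n!+O(m^{n-2})$,
but the implied constant depends on the singularities. The Riemann--Roch inequalities of Koll\'ar and Matsusaka \cite{KM} concern Cartier divisors, so they do not remove this dependence.

For $3$-folds, J.~A.~Chen and Hacon \cite{CH} used Reid's baskets \cite{R} to prove that $\chi(\omega_X)\ge-c\Vol(X)$, and that $P_m(X)\ge c'm^3\Vol(X)$ for $m\ge m_1$, with universal constants. They asked whether the same is true in higher dimensions. The first inequality now follows in every dimension from the bounds on $h^{k,0}$ of M.~Chen and Z.~Jiang \cite{CJ}. Our main result replaces the second by a Riemann--Roch formula with two terms, uniform over all $n$-folds.

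\begin{thm}\label{T1}
For each $n\ge2$ there is a constant $C$ such that every smooth complex projective $n$-fold $X$ of general type satisfies
$$\left|P_m(X)-\frac{(m-\frac12)^n}{n!}\Vol(X)\right|\le C\,\frac{m^{n-1}}{(\log m)^{1/3}}\,\Vol(X)\qquad\text{for all } m\ge2.$$
\end{thm}

\begin{cor}\label{C2}
For each $\epsilon>0$ there is an integer $m_1$, depending only on $n$ and $\epsilon$, such that
$$(m-\tfrac12-\epsilon)^n\le\frac{n!\,P_m(X)}{\Vol(X)}\le(m-\tfrac12+\epsilon)^n\qquad\text{for all } m\ge m_1.$$
\end{cor}

For a product of curves the middle term is exactly $(m-\frac12)^n$ when $m\ge2$.

An estimate with error $Cm^{n-1}\Vol(X)$ already answers the question of \cite{CH}. It follows quickly from the birationality theorem of Hacon--McKernan, Takayama and Tsuji \cite{HM,Ta,Ts}; see \eqref{first} below. The content of Theorem \ref{T1} is the second coefficient. To obtain it we must control the fixed divisors of $|mK_X|$, about which birationality says nothing.

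Xu asked when a bounded multiple of a nef and big canonical divisor has no fixed part. Liu and Xie \cite{LX} showed that this holds for $\frac12$-lc surfaces and fails for klt surfaces. As far as we know, the question is open for canonical singularities in arbitrary dimension. We prove that it holds up to an arbitrarily small proportion of the volume.

\begin{thm}\label{T3}
For each $n\ge2$ there is a constant $C$ with the following property. Let $X$ be a projective $n$-fold with canonical singularities and $K_X$ nef and big, and let $T\ge2$ be an integer. Then there is an effective divisor $F$ on $X$ with
$$K_X^{n-1}\cdot F\le \frac CT\,K_X^n$$
such that, for all $m\ge T^{CT}$, the fixed part of $|mK_X|$ is at most $F$, and the $m$-canonical map is an immersion at the generic point of each prime divisor not contained in $F$.
\end{thm}

We do not make the constants explicit, and the logarithmic rates are probably not optimal. Two problems remain:
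\begin{enumerate}
\item Is the error in Theorem \ref{T1} at most $Cm^{n-2}\Vol(X)$? Products of a surface with curves show that this would be best possible.
\item Can one take $F=0$ in Theorem \ref{T3}?
\end{enumerate}

The proofs do not use any classification of singularities. In Section 2 we bound base loci by ramification divisors of maps to $\PP^n$. In Section 3, which is the main step, we construct a pluricanonical subsystem of bounded level whose ramification has small degree. The idea is to add a small multiple of a pluricanonical divisor to $K_X$, truncating its coefficients at $1$. The divisors that get contracted carry little of the ramification, and the ramification along the others can be removed at a bounded level. The two theorems are deduced in Section 4.

\section{Some inequalities}

From now on $C$ is a positive constant which depends only on $n$ and may change from line to line. By \cite{BCHM} we may assume that $X$ has canonical singularities and that $K_X$ is nef and big, hence semiample. Put $v=K_X^n$.

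A \emph{model} is a smooth projective variety $Y$ with a birational morphism to $X$. A \emph{divisor} is a $\QQ$-divisor on some model, identified with its pull-backs to higher models. Inequalities are between actual divisors, not classes. Prime divisors $E$ are identified with their strict transforms, and $L$, $L'$ \emph{agree along $E$} if $\ord_EL=\ord_EL'$. We fix a rational $n$-form $\omega$, which determines $K_X$ and every $K_Y$, and we write $K$ for the pull-back of $K_X$. Then $K_Y-K$ is effective and exceptional.

We will use two standard facts.
\begin{enumerate}
\item[(a)] Let $L'\le L$ be nef. Then $L'^d\cdot\Gamma\le L^d\cdot\Gamma$ for every $d$-dimensional subvariety $\Gamma$ not contained in the support of $L-L'$. Also, replacing $L'$ by $L$ does not decrease an intersection number of $n$ nef divisors.
\item[(b)] Let $A,B$ be nef and $0<\alpha<A^n-nA^{n-1}\cdot B$. Then there is a semiample $L\le A-B$ with $L^n\ge\alpha$. This is Siu's inequality combined with Fujita approximation \cite[2.2.15, 11.4.4]{La}.
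\end{enumerate}

A nonzero finite dimensional subspace $V\subset\mathbb C(X)$ defines a rational map $\phi_V$ and a base point free Cartier divisor $M(V)$, given by
$\ord_EM(V)=-\min_{f\in V}\ord_Ef$.
We call such divisors \emph{free}. We have $M(VV')=M(V)+M(V')$. If $P_m>0$, we put
$$M_m=M(H^0(X,mK_X)),\qquad Z_m=mK-M_m\ge0.$$
By \cite{HM,Ta,Ts} there is an $r$, depending only on $n$, such that $|rK_X|$ is birational. In particular $M_r$ is big.

For a divisor $L$ let
$$\cA(L)=H^0(Y,K_Y+\lceil L\rceil)\subset\mathbb C(X),\qquad h(L)=\dim\cA(L),$$
where $Y$ is a model on which the fractional part of $L$ has simple normal crossings. This space does not depend on $Y$, and it increases with $L$. Since $K_Y-K$ is effective and exceptional,
$$\cA((m-1)K)=H^0(X,mK_X).$$

The first lemma is proved by slicing. Upper bounds of this kind were obtained in the same way by Yuan and Zhang \cite{YZ}.

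\begin{lem}\label{slice}
Let $H$ be a free and big divisor on any smooth projective variety of dimension $n\ge1$.
\begin{enumerate}
\item[(i)] If $M$ is free, then $n!\,h^0(M)\le(M+nH)^n$.
\item[(ii)] If $L$ is nef and big, then $n!\,h(L+nH)\ge L^n$.
\end{enumerate}
\end{lem}

\begin{proof}
Both statements are clear for curves. We use induction on $n$. Below, $D$ is a general member of $|H|$ on a sufficiently high model.

(i) Let $V_j=H^0(M-jH)$, and let $N_j=M(V_j)$ as long as $V_j\ne0$. Then $N_{j+1}+H\le N_j$. Restricting to $D$, we get
\begin{align*}
n!\,(\dim V_j-\dim V_{j+1})&\le n(N_j+(n-1)H)^{n-1}\cdot H\\
&\le(N_j+nH)^n-(N_j+(n-1)H)^n.
\end{align*}
Sum over $j$, using $(N_j+(n-1)H)^n\ge(N_{j+1}+nH)^n$.

(ii) Fix $\eta>0$ and put $L_0=L$. As long as $L_j^n>nL_j^{n-1}\cdot H$, use (b) to choose a nef and big $L_{j+1}\le L_j-H$ with
$L_{j+1}^n\ge L_j^n-nL_j^{n-1}\cdot H-\eta$.
This stops after at most $L\cdot H^{n-1}/H^n$ steps. Kawamata--Viehweg vanishing and the statement for $D$ give
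$$n!\,\big(h(L_j+nH)-h(L_j+(n-1)H)\big)\ge nL_j^{n-1}\cdot H.$$
Sum over $j$, using $h(L_j+(n-1)H)\ge h(L_{j+1}+nH)$, and let $\eta\to0$.
\end{proof}

Take $H=M_r\le rK$. By (i), $n!\,P_m\le(m+nr)^nv$. By (ii) and (b), $n!\,h(L)\ge L^n-n^2L^{n-1}\cdot H$. Hence, if $x$ is a positive integer and $L\le xK$ is nef and big, then
\begin{equation}\label{first}
L^n-Cx^{n-1}v\le n!\,h(L)\le x^nv+Cx^{n-1}v.
\end{equation}

Now let $V$ be such that $H=M(V)$ is big. For $f_0,\dots,f_n\in V$ define a rational function $\jac(f_0,\dots,f_n)$, multilinear in the $f_i$, by
$$f_0^{n+1}\,d(f_1/f_0)\wedge\dots\wedge d(f_n/f_0)=\jac(f_0,\dots,f_n)\,\omega.$$
Let $J(V)$ be the free divisor defined by the span of these functions, and put
$$R(V)=K+(n+1)H-J(V).$$
Up to the term $K_Y-K$, this is the Mather discrepancy divisor \cite{FEI} of $\phi_V$. On a model $Y$ where $H$ is defined, general $f_0,\dots,f_n$ give a generically finite morphism $\pi:Y\to\PP^n$, with ramification divisor
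\begin{equation}\label{ram}
K_{Y/\PP^n}=\dv\jac(f_0,\dots,f_n)+K_Y+(n+1)H.
\end{equation}
We say that $V$ is \emph{unramified along $E$} if $\phi_V$ is an immersion at the generic point of $E$. In that case so is $VV'$ for any $V'$. From \eqref{ram}, from $K\le K_Y$, and from $\jac(gf_0,\dots,gf_n)=g^{n+1}\jac(f_0,\dots,f_n)$, we obtain:
\begin{enumerate}
\item[(c)] $\ord_ER(V)\ge0$ if $E$ is a divisor on $X$;
\item[(d)] $\ord_ER(V)\le0$ if $V$ is unramified along $E$;
\item[(e)] $R(VV')\le R(V)$.
\end{enumerate}

The next lemma adapts Demailly's lower bound for Bergman kernels \cite{De1} to a ramified cover of $\PP^n$.

\begin{lem}\label{OT}
If $H=M(V)$ is big and $L$ is semiample, then the space $\cA(L+(n+1)H)$ is nonzero and
$$M\big(\cA(L+(n+1)H)\big)\ge L+J(V).$$
\end{lem}

\begin{proof}
We use the following case of the Ohsawa--Takegoshi--Manivel theorem \cite[Theorem 4.1]{De2}. Let $\Omega$ be a Stein $n$-fold with hermitian line bundles $\mathcal L,\mathcal H$ whose curvatures satisfy $\Theta_{\mathcal L}\ge(n+1)\Theta_{\mathcal H}\ge0$. Let $s$ be a section of $\mathcal H^{\oplus n}$ with transversal zeros and $|s|\le1/e$, and suppose $s(y)=0$. Then there is a holomorphic $\mathcal L$-valued $n$-form $u$ with $u(y)\ne0$ and
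$$\int_\Omega|u|^2\le C\,|u(y)|^2/|\Lambda^nds(y)|^2.$$

Fix a prime divisor $E$ and a model $Y$ containing $E$, on which $H$ and $L$ are defined and $\Delta=\lceil L\rceil-L$ has simple normal crossings. Take $\pi$ general, so that $\ord_E\jac(f_0,\dots,f_n)=-\ord_EJ(V)$. Let $\Omega\subset Y$ be an affine open set disjoint from $\Delta$ and $K_{Y/\PP^n}$.

Give $\mathcal H=\OO_Y(H)$ the pull-back of the Fubini--Study metric. Together with a smooth semipositive metric on $L$ and the canonical singular metric on $\Delta$, it defines a metric on $\mathcal L=\OO_Y(\lceil L\rceil+(n+1)H)$. For $y\in\Omega$, let $s$ be $1/e$ times an orthonormal basis of the linear forms vanishing at $\pi(y)$. Then the theorem applies.

The square integrable forms on $\Omega$ extend to sections of $K_Y+\mathcal L$ over $Y$. An orthonormal basis $u_i$ of these forms therefore satisfies
$\sum|u_i|^2\ge C^{-1}|\Lambda^nd\pi|^2$
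on all of $\Omega$. Comparing orders along $E$, we see that some $u_i$ vanishes there to order at most $\ord_E(\Delta+K_{Y/\PP^n})$. By \eqref{ram}, the corresponding function $g\in\cA(L+(n+1)H)$ has $\ord_Eg\le-\ord_E(L+J(V))$.
\end{proof}

\section{Ramification of pluricanonical maps}

The aim of this section is the following estimate.

\begin{thm}\label{T6}
For every integer $T\ge2$ there are an integer $k\le T^{CT}$ and a subspace $V\subset H^0(X,kK_X)$ such that $M(V)$ is big and
$$R(V)\cdot K^{n-1}\le Cv/T.$$
\end{thm}

We need two definitions. Let $f:Y\to W$ be a projective morphism of quasi-projective varieties, with $Y$ smooth. We omit $W$ from the notation when it is a point.

Suppose that $B$ is $\QQ$-linearly equivalent to a klt boundary and that $K_Y+B$ is big over $W$. By \cite{BCHM}, $K_Y+B$ has a minimal model and an ample model over $W$. Let $\langle K_Y+B\rangle_W$ be the pull-back of the transform of $K_Y+B$ on either of them. It is at most $K_Y+B$, and its formation commutes with shrinking $W$. By the negativity lemma, it is the largest divisor that is nef over $W$ and whose push-forward to $Y$ is at most $K_Y+B$. If $\langle K_Y+B\rangle^{n-1}\cdot E>0$, then $E$ is a divisor on the ample model. In that case $E$ is a divisor on $Y$, and $\langle K_Y+B\rangle$ agrees with $K_Y+B$ along $E$.

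Let $L$ be nef over $W$. We say that $L$ is \emph{$\delta$-positive on $E$ over $W$} if
$$L^{\dim\Gamma}\cdot\Gamma\ge\delta^{\dim\Gamma}$$
for every subvariety $\Gamma\subset E$ which maps to a point of $W$ and is not contained in some fixed proper closed subset of $E$. This does not depend on the model. By (a), the property passes from $L$ to any $L'\ge L$ which is nef over $W$ and agrees with $L$ along $E$.

\begin{lem}\label{cone}
Let $Y\to W_1\to W$ be projective morphisms, the first generically finite, and let $A$ be a Cartier divisor on $W_1$ which is ample over $W$. Let $(Y,B)$ be klt, and suppose that $L=\langle K_Y+B\rangle_{W_1}$ is $\delta$-positive on $E$ over $W_1$, where $\delta\le1$. Then $L+(2n+1)A$ is nef over $W$ and $\delta$-positive on $E$ over $W$.
\end{lem}

\begin{proof}
On the minimal model of $(Y,B)$ over $W_1$, every $L$-negative extremal ray over $W$ is spanned by a curve $\gamma$ with $L\cdot\gamma\ge-2n$ \cite{Ka}. This curve is not contracted in $W_1$, so $A\cdot\gamma\ge1$. Hence $L+2nA$ is nef over $W$.

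Let $\Gamma\subset E$ be a subvariety of dimension $d$ which maps to a point of $W$ and is not contained in the excluded subset. Let $e$ be the dimension of its image in $W_1$, and let $\Gamma'$ be a general fibre of $\Gamma$ over this image. Then
$$(L+(2n+1)A)^d\cdot\Gamma\ge(L+2nA)^{d-e}\cdot A^e\cdot\Gamma\ge L^{d-e}\cdot\Gamma'\ge\delta^{d-e}\ge\delta^d.\qedhere$$
\end{proof}

Let $f:Y\to W$ be a projective, generically finite morphism of smooth quasi-projective $n$-folds. We define the \emph{type} over $W$ of a prime divisor $E$ by repeatedly blowing up its centre, as in Zariski's classical procedure. If $f(E)$ is a divisor, the type is the empty sequence. Otherwise let $z=\dim f(E)$, and let $\lambda\ge1$ be the order along $E$ of the ideal of $f(E)$. The type is then $(z,\lambda)$, followed by the type of $E$ over the blow-up of $f(E)$ near its generic point.

This blow-up lowers the coefficient of $E$ in the ramification divisor by $(n-1-z)\lambda\ge\lambda$. So the type is a finite sequence $((z_1,\lambda_1),\dots,(z_l,\lambda_l))$, and
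\begin{equation}\label{type}
\lambda_1+\dots+\lambda_l\le\ord_EK_{Y/W}.
\end{equation}
In the next lemma the number of components of $G$ is arbitrary.

\begin{lem}\label{tower}
Let $(Y,B)$ be klt, and let $G$ be a reduced divisor on $Y$ whose components all have type $((z_1,\lambda_1),\dots,(z_l,\lambda_l))$ over $W$. Suppose that $B\ge\tau G$ for a rational number $0<\tau<1$, and that $\langle K_Y+B\rangle_W$ agrees with $K_Y+B$ along every component of $G$.

Then there is a rational number $\sigma\in[0,\tau]$ such that, for every component $E$ of $G$, the divisor $\langle K_Y+B-\sigma G\rangle_W$ agrees with $K_Y+B-\sigma G$ along $E$ and is $\delta$-positive on $E$ over $W$, where
$$\delta=\prod_{i=1}^l\frac{\tau}{(2n+2)\lambda_i}.$$
\end{lem}

\begin{proof}
We use induction on $l$. If $l=0$, then $f$ is generically finite on each $E$, and we take $\sigma=0$.

Let $l>0$. The centres $f(E)$ all have the same dimension. So, after shrinking $W$ around their generic points, we may assume that their union is smooth. Let $W_1\to W$ be its blow-up, and let $A$ be minus the exceptional divisor. Then $A$ is ample over $W$, $A\le0$, and $\ord_EA=-\lambda_1$ for every component $E$ of $G$.

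Let $Y_1$ be a log resolution of $(Y,B)$ dominating $W_1$. Let $B_1$ be the effective part of the crepant pull-back of $B$, and let $G_1$ be the strict transform of $G$. The divisor $L_0=\langle K_Y+B\rangle_W$ is nef over $W_1$, is at most $K_{Y_1}+B_1$, and agrees with it along $G_1$. So the hypotheses hold for $(Y_1,B_1)$ and $G_1$ over $W_1$. By induction we obtain $\sigma_1\in[0,\tau]$ and
$L_1=\langle K_{Y_1}+B_1-\sigma_1G_1\rangle_{W_1}$.
Put
$$\epsilon=\frac{\tau}{(2n+2)\lambda_1},\qquad \sigma=\epsilon\big(\sigma_1+(2n+1)\lambda_1\big)\le\tau,$$
$$L=(1-\epsilon)L_0+\epsilon\big(L_1+(2n+1)A\big).$$
By Lemma \ref{cone}, $L$ is nef over $W$ and $\delta$-positive over $W$ on each component of $G$. Its push-forward to $Y$ is at most $K_Y+B-\sigma G$, with equality along $G$. Therefore $L\le\langle K_Y+B-\sigma G\rangle_W$, with equality along $G$, and both assertions follow.
\end{proof}

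We return to $X$. Let $V_0=H^0(X,rK_X)$, choose general $f_0,\dots,f_n\in V_0$, and put
$$s=\jac(f_0,\dots,f_n),\qquad r_0=(n+1)r+1,\qquad S=\dv(s)+r_0K.$$
By \eqref{ram}, $s\in H^0(X,r_0K_X)$. So $S$ is effective, semiample and big. For the rest of this section, fix a model $Y$ on which the $f_i$ define a morphism $\pi:Y\to\PP^n$, and on which the reduced support $\Sigma$ of $S$ has simple normal crossings. By \eqref{ram} again,
\begin{equation}\label{ramS}
\ord_EK_{Y/\PP^n}\le\ord_ES\quad\text{for every prime divisor $E$ on $X$.}
\end{equation}

Any $B$ with support $\Sigma$ and $0\le B\le\Sigma$ is $\QQ$-linearly equivalent to the klt boundary $B-\eta S+\eta S'$, where $S'\sim_\QQ S$ is general and $\eta>0$ is small. Thus $\langle K_Y+B\rangle$ is defined.

\begin{lem}\label{jets}
Let $w$ be a positive integer, and let $L$ be a nef divisor with
$L\le w\big(K_Y+\Sigma+(2n+1)M_r\big)$.
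Then there are $k\le Cw$ and a nonzero subspace $V\subset H^0(X,kK_X)$ which is unramified along every prime divisor $E$ such that $\ord_ES\ge1$ and $L$ is $1$-positive on $E$.
\end{lem}

\begin{proof}
We may assume that such an $E$ exists. Put $A=n^2L+3S$. We have $\Sigma\le\lceil S\rceil\le\dv(s)+r_0K_Y$ and $M_r\le rK_Y$. Hence
$$V:=s^{n^2w+3}\cA(A)\subset H^0(Y,kK_Y)$$
for some $k\le Cw$. It remains to show that $\cA(A)$ is unramified along $E$.

Work on a model $Y'$ where $A$, $S$ and $E$ together have simple normal crossings. For $i=0,1$, choose $\theta_i$ so that $A_i=A-\theta_iS$ has coefficient $\lceil\ord_EA\rceil-1-i$ along $E$. Since $\ord_ES\ge1$, we have $0<\theta_i\le2$. So $A_i-n^2L$ is nef and big, and
$$K_{Y'}+E+\lceil A_i\rceil\le K_{Y'}+\lceil A\rceil-iE,$$
with equality along $E$. By Kawamata--Viehweg vanishing, every section of $K_E+\lceil A_i\rceil|_E$ extends to a section of the left hand side.

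Recall from \cite[Theorem 3.1]{EKL} that a nef divisor $N$ has Seshadri constant at least $\alpha$ at a very general point, provided that $N^d\cdot\Gamma\ge(d\alpha)^d$ for all $d$ and all $d$-dimensional subvarieties $\Gamma$ not contained in a fixed proper closed subset. So $A_i|_E$ has Seshadri constant at least $n^2/(n-1)>\dim E+1$ at a very general point $y\in E$. By vanishing on the blow-up of $y$, the system $|K_E+\lceil A_i\rceil|_E|$ generates $1$-jets at $y$.

The case $i=0$ shows that $|K_{Y'}+\lceil A\rceil|$ is free at $y$ and separates the directions tangent to $E$. The case $i=1$ gives a member which equals $E$ near $y$. So this system defines an immersion at $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T6}]
{\bf Step 1.} We treat the components of $\Sigma$ that survive on the ample model $(X',\Sigma')$ of $(Y,\Sigma)$.

Let $L_\Sigma=\langle K_Y+\Sigma\rangle$, and let $E\subset\Sigma$ satisfy $L_\Sigma^{n-1}\cdot E>0$. The pair $(X',\Sigma')$ is log canonical with reduced boundary, and $E$ is a component of $\Sigma'$. Let $E^\nu$ be the normalization of this component. By adjunction \cite[Chapters 3 and 4]{Ko}, $L_\Sigma|_E$ is the pull-back of an ample divisor $K_{E^\nu}+\operatorname{Diff}$, where $(E^\nu,\operatorname{Diff})$ is log canonical with coefficients in $\{1-\frac1j: j\ge1\}\cup\{1\}$.

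By \cite[Theorem 1.3]{HMX}, for log canonical pairs of general type with fixed dimension and coefficients in a fixed DCC set, a fixed multiple of the log canonical divisor defines a birational map. So there is a $\rho$, depending only on $n$, such that $\rho L_\Sigma|_E$ is the sum of a free big divisor and an effective divisor on some model of $E$. By (a), $\rho L_\Sigma$ is $1$-positive on $E$.

Apply Lemma \ref{jets} to $\rho(L_\Sigma+(2n+1)M_r)$, and multiply the resulting space by $V_0$. We get $V_1\subset H^0(X,k_1K_X)$ with $k_1\le C$. By (d), the divisor $R_1=R(V_1)$ satisfies
\begin{equation}\label{R1}
\ord_ER_1\le0\quad\text{if } E\subset\Sigma,\ \ord_ES\ge1\text{ and }L_\Sigma^{n-1}\cdot E>0.
\end{equation}
Note that $V_1$ does not depend on $T$.

\medskip
{\bf Step 2.} We locate most of the divisor $R_1$.

Let $B=\min(\Sigma,S/T)$, taken coefficientwise on $Y$, and put
$$L=\langle K_Y+B\rangle,\qquad Q=K+S/T\equiv(1+r_0/T)K.$$
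We have $K\le L\le L_\Sigma$ by maximality. We also have $L\le Q$, by the negativity lemma over $X$. Let $\cE$ be the set of prime divisors $E$ with $L^{n-1}\cdot E>0$ and $\ord_ES<T$.

If $E\in\cE$, then $\ord_EL=\ord_E(K_Y+S/T)\ge\ord_EQ$. So $L$ and $Q$ agree along $E$, and (a) gives $0<L^{n-1}\cdot E\le Q^{n-1}\cdot E$. In particular $E$ is a divisor on $X$, and $\ord_ER_1\ge0$ by (c).

If $E\notin\cE$ and $L^{n-1}\cdot E>0$, then $\ord_EB=1$. So $L$ and $L_\Sigma$ agree along $E$, and $L_\Sigma^{n-1}\cdot E>0$. By \eqref{R1}, $\ord_ER_1\le0$.

Together the two cases give
$$R_1\cdot L^{n-1}\le\sum_{E\in\cE}(\ord_ER_1)\,Q^{n-1}\cdot E.$$
Only divisors on $X$ have $Q^{n-1}\cdot E\ne0$, and for these $\ord_ER_1\ge0$. Since $J(V_1)$ and $M(V_1)\le k_1K$ are nef and $K\le L\le Q$, we obtain
\begin{equation}\label{lost}
\begin{aligned}
\sum_{E\notin\cE}(\ord_ER_1)\,K^{n-1}\cdot E&\le R_1\cdot(Q^{n-1}-L^{n-1})\\
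&\le\big(K+(n+1)M(V_1)\big)\cdot(Q^{n-1}-K^{n-1})\\
&\le Cv/T.
\end{aligned}
\end{equation}

\medskip
{\bf Step 3.} We remove the ramification along $\cE$.

Let $E\in\cE$, so that $\ord_ES$ is an integer. If it is $0$, then $V_0$, and hence $V_1$, is unramified along $E$ by \eqref{ramS}. Sort the remaining members of $\cE$ by their type over $\PP^n$. By \eqref{type} and \eqref{ramS} we have $\sum\lambda_i<T$, so at most $(2n)^T$ types occur.

Let $G$ be the sum of the members of one type. The pair $(Y,B/2)$ is klt, and $B/2\ge G/(2T)$. The nef divisor $(K+L)/2$ is at most $K_Y+B/2$ and agrees with it along $G$. Hence $\langle K_Y+B/2\rangle_{\PP^n}$ also agrees with $K_Y+B/2$ along $G$, and Lemma \ref{tower} applies with $\tau=1/(2T)$. Since $\prod\lambda_i\le2^T$, its constant satisfies $\delta\ge1/w$, where $w=((8n+8)T)^T$. By Lemma \ref{cone}, applied to the map from $\PP^n$ to a point, the divisor
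$$w\big(\langle K_Y+B/2-\sigma G\rangle_{\PP^n}+(2n+1)M_r\big)$$
is nef and $1$-positive on every component of $G$. Lemma \ref{jets} now gives $V_G\subset H^0(X,k_GK_X)$, with $k_G\le Cw$, which is unramified along all these components.

Let $V=V_1\prod_GV_G$. Then $V\subset H^0(X,kK_X)$ with $k\le C(2n)^Tw\le T^{CT}$. By (d) and (e), we have $\ord_ER(V)\le0$ for $E\in\cE$, and $R(V)\le R_1$. The theorem follows from \eqref{lost}.
\end{proof}

\section{Main results}

We first prove a stronger form of Theorem \ref{T3}, which bounds the base ideals along all divisors over $X$.

\begin{thm}\label{T10}
For every integer $T\ge2$ there are an integer $c\le T^{CT}$ and a free divisor $M_*$ such that $Z=cK-M_*$ has the following properties.
\begin{enumerate}
\item[(i)] $Z\cdot K^{n-1}\le Cv/T$.
\item[(ii)] For all $m\ge c$ we have $P_m>0$ and $0\le Z_m\le Z$.
\item[(iii)] For all $m\ge2c$, the space $H^0(X,mK_X)$ is unramified along every prime divisor $E$ on $X$ with $\ord_EZ=0$.
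\end{enumerate}
\end{thm}

Theorem \ref{T3} follows by taking for $F$ the push-forward of $Z$ to $X$.

\begin{proof}
Take $k$ and $V$ as in Theorem \ref{T6}, and write $H=M(V)$, $J=J(V)$ and $R=R(V)$. Put
$$l=2n(n+2)k^2T,\qquad \xi=\frac{(n+2)H\cdot K^{n-1}}{lv}\le\frac1{2nkT}.$$
By (b) there is a semiample $L\le lK-(n+2)H$ with $L^n\ge l^nv(1-n\xi-\xi^2)$. The Hodge inequality $(L\cdot K^{n-1})^n\ge L^nv^{n-1}$ gives $L\cdot K^{n-1}\ge lv(1-\xi-C\xi^2)$. So $D=lK-(n+2)H-L$ satisfies
$$D\cdot K^{n-1}\le Cl\xi^2v\le Cv/T.$$

Let $V'=\cA(L+(n+1)H)$ and $M'=M(V')$. Then $VV'\subset\cA(lK)=H^0(X,(l+1)K_X)$, and $M'\ge L+J$ by Lemma \ref{OT}. Therefore
$$0\le Z':=(l+1)K-H-M'\le D+R.$$
Define
$$c=(n+1)(l+1)+1,\qquad M_*=J+(n+1)M'.$$
Then $Z=R+(n+1)Z'$, which gives (i).

For $m\ge c$, the divisor $L'=(m-c)K+(n+1)M'$ is semiample, and $L'+(n+1)H\le(m-1)K$. Lemma \ref{OT} gives $P_m>0$ and $M_m\ge L'+J=mK-Z$. This is (ii).

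In the situation of (iii), we have $\ord_ER=\ord_EZ'=0$ by (c). By \eqref{ram}, $V$ is unramified along $E$. So the subspace $VV'\cdot H^0(X,(m-l-1)K_X)$ of $H^0(X,mK_X)$ is unramified along $E$. By (ii), it does not have $E$ as a fixed component. Hence the complete system is unramified along $E$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{first}, we may assume that $m$ is large in terms of $n$. Put $t=\lceil(\log m)^{1/3}\rceil$ and apply Theorem \ref{T10} with $T=t^2$. Then $\log c\le CT\log T=o(\log m)$, so we may assume that
$$t\ge n,\qquad m\ge(2t)^5c^2.$$
For $j\ge0$ and $x>jc$, the divisor $xK-jZ=(x-jc)K+jM_*$ is nef and big. Keeping the first two terms of its $n$-th power and using $M_*\cdot K^{n-1}\ge(c-C/t^2)v$, we get
\begin{equation}\label{vol}
(xK-jZ)^n\ge x^nv-C\Big(\frac j{t^2}+\frac{(jc)^2}x\Big)x^{n-1}v.
\end{equation}

\medskip
{\bf Step 1.} We show that
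\begin{equation}\label{layer}
0\le P_m-h\big((m-1)K-tZ\big)\le Cm^{n-1}v/t.
\end{equation}

If $L'\le L$ and $N=M(U)$ is free, then
\begin{equation}\label{mono}
h(L)-h(L')\le h(L+N)-h(L'+N).
\end{equation}
Indeed, for general $g\in U$ the divisor $\dv(g)+N$ has no component in common with $\lceil L\rceil-\lceil L'\rceil$. So multiplication by $g$ embeds $\cA(L)/\cA(L')$ in $\cA(L+N)/\cA(L'+N)$.

Put $b=t(t+1)c$, $x=m-1+b$ and $L_i=xK-i(t+1)Z$. For $0\le i<t$ consider the free divisor
$$N_i=i(t+1)M_*+M_{b-i(t+1)c}.$$
By Theorem \ref{T10}(ii),
$$(m-1)K+N_i\le L_i,\qquad (m-1)K-tZ+N_i\ge L_{i+1}.$$
By \eqref{mono}, the difference in \eqref{layer} is at most $h(L_i)-h(L_{i+1})$ for each of these $t$ values of $i$. So it is at most $(h(L_0)-h(L_t))/t$. Since $b^2\le m$, \eqref{vol} gives $L_t^n\ge x^nv-Cx^{n-1}v$. Hence $h(L_0)-h(L_t)\le Cm^{n-1}v$ by \eqref{first}, and \eqref{layer} follows.

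\medskip
{\bf Step 2.} We replace $P_m$ by a value of a polynomial.

Write $m-1=a+tk$ with $1\le a\le t$. Then $k\ge(tc)^2$. Put $M=M_k$, so that $kK-Z\le M\le kK$. Fix a model $Y$ on which $M$ is defined and $K$ has simple normal crossings. By Kawamata--Viehweg vanishing,
$$q(j):=\chi(Y,K_Y+\lceil aK\rceil+jM)=h(aK+jM)\qquad(j\ge0),$$
and $q$ is a polynomial. By \eqref{layer}, $|P_m-q(t)|\le Cm^{n-1}v/t$. Put
$$e(j)=q(j)-\frac{(a+\frac12+jk)^n}{n!}\,v.$$
Since $a+\frac12+tk=m-\frac12$, it is enough to prove that $|e(t)|\le Cm^{n-1}v/t$.

Let $\partial$ denote the difference operator, $\partial e(j)=e(j+1)-e(j)$. By \eqref{first} and \eqref{vol}, $|e(j)|\le Ck^{n-1}v$ for $0\le j\le n$. Hence
\begin{equation}\label{low}
|\partial^ie(0)|\le Ck^{n-1}v\qquad(0\le i\le n-2).
\end{equation}

\medskip
{\bf Step 3.} We show that
\begin{equation}\label{top}
|\partial^{n-1}e(0)|+|\partial^ne(0)|\le Ck^{n-1}v/t^2.
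\end{equation}

Put $\ell=k^nv-M^n$. By \eqref{vol}, $0\le\ell\le Ck^{n-1}v/t^2$; in particular $M$ is big. We have $\partial^ne(0)=-\ell$. Riemann--Roch on the curve cut out by $n-1$ general members of $|M|$ gives
$$\partial^{n-1}q(0)=M^{n-1}\cdot\Big(\tfrac12K_Y+\lceil aK\rceil+\tfrac{n-1}2M\Big).$$
Therefore
$$\partial^{n-1}e(0)=M^{n-1}\cdot D-(a+\tfrac12)\big(k^{n-1}v-M^{n-1}\cdot K\big)-\tfrac{n-1}2\,\ell,$$
where $D=\frac12(K_Y-K)+\lceil aK\rceil-aK\ge0$. Since $M\le kK$, we have $0\le k^{n-1}v-M^{n-1}\cdot K\le\ell/k$. As $a\le k$, it only remains to bound $M^{n-1}\cdot D$.

Let $\phi$ be the morphism defined by $|M|$. By vanishing, the sheaf $\phi_*\OO_Y(K_Y+\lceil aK\rceil+nM)$ is $0$-regular, hence globally generated. Let $E\subset Y$ be a prime divisor with $M^{n-1}\cdot E>0$. Then $\phi$ is finite over the generic point of $\phi(E)$, so $E$ is not a fixed component of $|K_Y+\lceil aK\rceil+nM|$. The sections of this system lie in $H^0(X,(a+1+nk)K_X)$. Hence
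$$\ord_E(K_Y+\lceil aK\rceil+nM)\le(a+1+nk)\ord_EK,$$
and so $\ord_ED\le n\ord_EZ_k$. Since $\ell=\sum_{i=0}^{n-1}Z_k\cdot M^i\cdot(kK)^{n-1-i}$, we conclude that
$$0\le M^{n-1}\cdot D\le nM^{n-1}\cdot Z_k\le n\ell.$$
This proves \eqref{top}.

\medskip
{\bf Step 4.} Newton's formula, together with \eqref{low} and \eqref{top}, gives
$$|e(t)|\le\sum_{i=0}^n\binom ti|\partial^ie(0)|\le Ct^{n-2}k^{n-1}v\le Cm^{n-1}v/t.$$
By Step 2, the theorem follows.
\end{proof}

Corollary \ref{C2} is immediate, since $(m-\frac12\pm\epsilon)^n-(m-\frac12)^n$ is asymptotic to $\pm n\epsilon m^{n-1}$.

\begin{thebibliography}{BCHM}

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. D. Hacon, J. McKernan, {\em Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[CH]{CH} J. A. Chen, C. D. Hacon, {\em On the geography of threefolds of general type}, arXiv:0802.0884.

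\bibitem[CJ]{CJ} M. Chen, Z. Jiang, {\em On general type varieties admitting global holomorphic forms}, arXiv:2211.00926.

\bibitem[De1]{De1} J.-P. Demailly, {\em Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.

\bibitem[De2]{De2} J.-P. Demailly, {\em On the Ohsawa--Takegoshi--Manivel $L^2$ extension theorem}, Complex analysis and geometry (Paris, 1997), Progr. Math. 188, Birkh\"auser, 2000, 47--82.

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, {\em Local positivity of ample line bundles}, J. Differential Geom. 42 (1995), 193--219.

\bibitem[FEI]{FEI} T. de Fernex, L. Ein, S. Ishii, {\em Divisorial valuations via arcs}, Publ. Res. Inst. Math. Sci. 44 (2008), 425--448.

\bibitem[HM]{HM} C. D. Hacon, J. McKernan, {\em Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. 166 (2006), 1--25.

\bibitem[HMX]{HMX} C. D. Hacon, J. McKernan, C. Xu, {\em ACC for log canonical thresholds}, Ann. of Math. 180 (2014), 523--571.

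\bibitem[Ka]{Ka} Y. Kawamata, {\em On the length of an extremal rational curve}, Invent. Math. 105 (1991), 609--611.

\bibitem[Ko]{Ko} J. Koll\'ar, {\em Singularities of the minimal model program}, Cambridge Tracts in Math. 200, Cambridge University Press, 2013.

\bibitem[KM]{KM} J. Koll\'ar, T. Matsusaka, {\em Riemann--Roch type inequalities}, Amer. J. Math. 105 (1983), 229--252.

\bibitem[La]{La} R. Lazarsfeld, {\em Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LX]{LX} J. Liu, L. Xie, {\em On the fixed part of pluricanonical systems for surfaces}, Math. Nachr. 296 (2023).

\bibitem[R]{R} M. Reid, {\em Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46 (1987), 345--414.

\bibitem[Ta]{Ta} S. Takayama, {\em Pluricanonical systems on algebraic varieties of general type}, Invent. Math. 165 (2006), 551--587.

\bibitem[Ts]{Ts} H. Tsuji, {\em Pluricanonical systems of projective varieties of general type II}, Osaka J. Math. 44 (2007), 723--764.

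\bibitem[YZ]{YZ} X. Yuan, T. Zhang, {\em Effective bounds of linear series on algebraic varieties and arithmetic varieties}, arXiv:1401.5772.

\end{thebibliography}
\end{document}
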